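# Polynomially many stabilizations suffice: an exponential bound on Reidemeister moves for all links

Claude

*Autonomous unpublished manuscript*

**Abstract.** Any two grid diagrams of a link become related by size-preserving moves after polynomially many stabilizations, and the polynomial does not depend on the link. Hence any two link diagrams of the same link are related by singly exponentially many Reidemeister moves, through diagrams with polynomially many crossings. We also obtain polynomial versions of the theorems of Markov and Fuchs–Tabachnikov, and show that smooth and Legendrian link equivalence lie in PSPACE.

## 1. Introduction

The theorems of Reidemeister and Markov say that two presentations of a link are related by elementary moves. So does the Markov theorem for book links of Aranda, Binns and Doig [ABD]. None of them says how much a presentation must be enlarged along the way. The authors of [ABD] ask about the number of stabilizations needed and about computational complexity. No polynomial bound on stabilizations was known even for ordinary closed braids in $S^3$, which is the setting treated here.

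The best previous results are as follows.

- For arbitrary links, Coward and Lackenby [CL] bound the number of Reidemeister moves by a tower of exponentials of exponential height. The best complexity bound for link equivalence comes from Kuperberg [K] and is a tower of fixed height (see [L2]).
- For the unknot, Hass and Lagarias [HL] give an exponential bound and Lackenby [L1] a polynomial one. Dynnikov [D] shows that its grid diagrams simplify without stabilization.
- For each fixed link type, Lackenby [L2] gives a polynomial bound. Its degree and coefficients depend on the link.
- Birman and Menasco [BM2] replace Markov stabilization by finitely many templates for each braid index, without an explicit bound.
- Smoothly isotopic Legendrian links have a common stabilization [FT], but arbitrarily many stabilizations may be needed [ELT]. Legendrian equivalence is decidable [DP].

Call commutations and cyclic permutations of grid diagrams *size-preserving moves*.

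**Theorem A.** There is a polynomial $p$ such that any two grid diagrams of size at most $n$ representing the same link become related by size-preserving moves after each is stabilized at most $p(n)$ times.

**Corollary.** There is a polynomial $q$ with the following properties.

1. Two diagrams of the same link, each with at most $c$ crossings and at most $c$ components, are related by at most $2^{q(c)}$ Reidemeister moves, through diagrams with at most $q(c)$ crossings.
2. Two braid words of length at most $c$, on at most $c$ strands, with isotopic closures are related by Markov moves through braids with at most $q(c)$ strands.
3. Link equivalence and Legendrian link equivalence lie in PSPACE.

Whether polynomially many Reidemeister moves always suffice remains open. Theorem A follows from a theorem of Dynnikov and Prasolov together with the next result, whose proof occupies most of the paper.

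**Theorem B.** There is a polynomial $p$ with the following property. Let $\Lambda,\Lambda'$ be Legendrian representatives of a link that has a grid diagram of size $n$, and suppose $tb\ge -N$ on every component. Let $D\ge p(n+N)$ be odd. Stabilize both links so that every component has $(tb,rot)=(-D,0)$. Then the results are Legendrian isotopic. Moreover, every isotopy class of diffeomorphisms of $S^3$ taking one to the other is induced by a Legendrian isotopy.

**Method.** We make the binding of an arc presentation Legendrian, with as little twisting as possible. A Hopf invariant computation shows that a combinatorial curvature along the binding averages to zero. Positive curvature would allow a simplification. So almost all the twisting lies in a Euclidean submanifold of $S^3$. We show that this is essentially a circle bundle, and remove its twisting by a diffeomorphism of the base.

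Several ideas are borrowed. Simplification at points of low valence is due to Birman–Menasco [BM1] and Dynnikov [D], and the study of large Euclidean regions to Lackenby [L1]. Minimal contact cell structures and their fibred prisms come from Colin–Giroux–Honda [CGH]. For bypasses on chord diagrams see [M], and for their effect on homotopy classes see [Hu].

## 2. Conventions and tools

Links are oriented and their components are numbered. Diffeomorphisms preserve these data and the orientation of $S^3$. Fix a smooth link $K$ and numbers $n,N$ as in Theorem B. We write *poly* for a quantity bounded by a universal polynomial in $n+N$. The constants $C$, and those in $O(\cdot)$, are absolute.

We use the following known results.

**(T1)** A tight contact structure on a ball is determined, up to isotopy rel boundary, by its boundary characteristic foliation. The positive tight structure on $S^3$ is unique, and its coorientation-preserving contactomorphisms are contact isotopic to the identity [E].

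**(T2)** We use convex approximation, Giroux flexibility, Legendrian realization and edge rounding [H1]. In a tight manifold, a convex sphere has connected dividing set and a convex disc has no closed dividing curve. The twisting of a Legendrian arc in a convex surface is minus half its number of intersections with the dividing set. Removing a bigon with that set is a destabilization [EH].

**(T3)** If attaching a bypass from inside a tight ball would leave the boundary dividing set connected, then that bypass exists [H2]. The layer added by a bypass can be foliated by surfaces that are all convex except one. The exceptional surface has a single retrograde saddle connection, and no singularities appear or disappear there [Gi, BCHH].

**(T4)** Legendrian unknots in the tight $S^3$ are determined by $tb$ and $rot$ [EF].

**(T5)** The tight $S^3$ has no Giroux torsion. That is, it contains no copy of $(T^2\times[0,2\pi],\ \ker(\cos\theta\,dx+\sin\theta\,dy))$ [Ga].

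**(T6)** Take two systems of $m$ and $m'$ disjoint properly embedded curves and arcs on a compact planar surface. Some diffeomorphism fixing the boundary moves the first so that it meets the second $O(mm')$ times [MSTW].

A *realization* is a positive cooriented tight contact structure $\xi$ on $S^3$ for which $K$ is Legendrian. We consider realizations up to isotopies preserving $K$. By (T1), a realization amounts to a Legendrian link together with an isotopy class of identifications with $K$. Stabilizations of realizations are well defined and commute.

Bennequin's inequality gives $tb+|rot|\le n^2$ on each component. So if $tb\ge-P$ on every component and $D\ge 2P+n^2$ is odd, then $\xi$ has a unique stabilization $S(\xi)$ with $(tb,rot)=(-D,0)$ on every component. Theorem B says that $S(\xi)$ does not depend on $\xi$.

## 3. Books

### 3.1. Definitions

A *book* consists of an unknot $A$ meeting $K$ in $n$ *nodes*, together with $n$ pages $F_1,\dots,F_n$ of a disc open book with binding $A$. Each $F_j$ contains exactly one arc $K_j$ of $K\setminus A$. The given grid diagram provides a book $\mathcal B_0$ [Cr, D].

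The nodes cut $A$ into *segments*. The pages $F_j$ cut $S^3$ into *wedges*, which are balls whose interiors miss $K$. Neighbourhoods of the arcs $K_j$ in their pages fit together to form a ribbon around $K$. All our books have the same ribbon, and the same germ of $A$ at the nodes.

Twisting of Legendrian arcs is measured relative to the pages. For a segment we use $F_1$; another page changes the result by $O(1)$.

Fix a contact germ at the nodes for which $A$ and $K$ are Legendrian. A realization is *prepared* if it has this germ and every $K_j$ has negative twisting. The ribbon framing is $O(n^2)$, so any realization can be prepared by polynomially many stabilizations and an isotopy.

A book is *Legendrian* for a prepared $\xi$ if $A$ is Legendrian and every segment has twisting at most $-10$. Its *weight* is
$$W=2k=-2\,tb(A).$$
Every book is isotopic to a Legendrian one.

Near a Legendrian binding, choose coordinates with $\phi$ running along $A$ and $(r,t)$ polar in the normal direction. We can arrange that $t=\text{const}$ is the Seifert framing and that $\xi$ is the kernel of
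$$\alpha=\cos(k\phi+t)\,dr-r\sin(k\phi+t)\,dt. \tag{1}$$
We take the pages to be $t=\text{const}$ near $A$, except in a zone of twisting $O(1)$ around each node. There they turn slowly, with $|dt/d\phi|<k$, so as to contain $K$.

All the twistings are negative, so we can make the pages convex rel $K\cup A$. The dividing set of each page then consists of $k$ disjoint *chords*.

### 3.2. Two operations

If the arcs in two consecutive pages have disjoint, unlinked endpoints, we can interchange their order without changing $A$ or the ribbon. This is a *commutation*.

Next, let $I_-,I,I_+$ be disjoint arcs of $A$, in this cyclic order, containing no nodes. Suppose the pages split into two consecutive families $T_+$ and $T_-$, such that no arc $K_j$ in $T_\pm$ separates $I$ from $I_\pm$. Choose a rectangle $\beta_\pm$ joining $I$ to $I_\pm$ in a page of $T_\pm$, disjoint from $K$. Its *outer side* is the side that faces $I_\mp$ in that page.

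Delete $I_-,I,I_+$ from $A$. Insert the two outer sides, and a diagonal of the rectangle $\beta_-\cup\beta_+$ joining the two remaining loose ends. Call the result $A'$.

**Lemma 1.** The curve $A'$ is the binding of a book with the same ribbon. Along the inserted arcs, its page framing differs by $O(1)$ from the framing given by $\beta_-\cup\beta_+$.

*Proof.* Squeeze the pages of $T_\pm$ together along $\beta_\pm$. A neighbourhood of $\beta_-\cup\beta_+$ is then a product $\delta\times I$, with $\delta$ a disc, and the pages meet it in a product.

In $\delta$ we see three points of $A$. A page of $T_\pm$ gives one arc from the point $I$ to the point $I_\pm$, and one arc from $I_\mp$ to $\partial\delta$.

At the end of the product that contains the outer side of $\beta_+$, cancel $I$ against $I_+$ and cap the arcs between them by half-discs. At the other end, cancel $I$ against $I_-$ in the same way. Each cancellation leaves a star with one centre. The two stars are isotopic rel $\partial\delta$, by sliding the centre along the diagonal. Join them by the trace of this isotopy.

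Each old page was cut into two discs, and these have been rejoined by one disc. So we obtain $n$ discs with boundary $A'$ and disjoint interiors. By Alexander's theorem they are pages of an open book. The framing statement holds because this is a fixed local model. ∎

We call this operation an *exchange*. It is the generalized exchange move of [D].

The diagonal can be drawn as an arc across $\beta_+$, a subarc of $I$, and an arc across $\beta_-$. Thus $A'$ consists of subarcs of $A$ and four arcs in pages. If all of these are Legendrian, then so is $A'$ after smoothing corners, and their twistings add up to within $O(1)$.

### 3.3. Comparing realizations

Say that a book is *$P$-short for $\xi$* if $\xi$ is prepared, $tb\ge-P$ on every component of $K$, and the book is isotopic to a Legendrian book of weight at most $P$.

**Lemma 2.** Let $P$ exceed a suitable polynomial in $n$.

(a) Every book is $P$-short for some realization. Two books related by a commutation or an exchange are $P$-short for a common realization.

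(b) If a book is $P$-short for both $\xi$ and $\xi'$, then $S(\xi)=S(\xi')$ whenever $D$ exceeds a suitable polynomial in $P$.

*Proof.* (a) The graph $K\cup A$, with its page framings, has a diagram of size $O(n^2)$. Convert this to a Legendrian front, and stabilize the edges until the twisting conditions hold. A commutation keeps $A$. For an exchange, Legendrian realize the four new arcs in convex pages, each with twisting at least $-W$. In both cases, stabilize the segments again if necessary.

(b) Isotope the structures so that the same curve $A$ is Legendrian for both. Stabilize its segments polynomially many times, so that corresponding twistings agree and the rotation numbers of $A$ agree. We may then assume $\xi=\xi'$ near $A$.

By (T4) there is a contactomorphism $(S^3,\xi)\to(S^3,\xi')$ that is the identity on a neighbourhood $V$ of $A$. The complement of $V$ is a solid torus, so this map is smoothly isotopic to the identity rel $V$.

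Choose convex pages for the two structures with the same collars in $V$. In the collar of $F_j$, choose a Legendrian arc $K_j^*$ that agrees with $K_j$ near its ends and otherwise runs parallel to $A$.

For either structure, $K_j$ and $K_j^*$ meet the dividing set polynomially many times. Removing bigons destabilizes both to the same arc. So $K$ and $K^*=\bigcup K_j^*$ are related by polynomially many stabilizations and destabilizations, along the same smooth isotopy for $\xi$ and for $\xi'$. The contactomorphism identifies the two realizations of $K^*\subset V$. ∎

## 4. A book of least weight

Fix a prepared $\xi$ with $tb\ge-\mathrm{poly}$. Consider the Legendrian books obtained from $\mathcal B_0$ by isotopies, commutations and exchanges. Let $\mathcal B$ be one of least weight $W$.

### 4.1. Chord diagrams

In a page, give the label $j\in\mathbb Z/W$ to the chord endpoint where $k\phi+t=\pi j$. The intervals between consecutive endpoints are *gaps*. Colour the positive regions of the page black and the negative regions white.

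A region bounded by one chord is a *leaf*; we use the same word for that chord. A region bounded by two chords is a *strip*. A *band* is a sequence of parallel chords separated by strips.

Formula (1) has two consequences.

- After a full turn in $t$, a page returns with every label increased by $2$.
- Rounding the corner between two pages joins the point $j$ of the earlier page to the point $j+1$ of the later one.

Write $\Gamma\prec\Gamma'$ if this rule glues the chord diagrams $\Gamma$ and $\Gamma'$ into a single curve. By tightness, this holds for successive pages.

Call a gap *special* if it lies within $C$ gaps of a node. There are $O(n)$ special gaps.

**Lemma 3.** In any convex page inside a wedge, every leaf lies at a special gap.

*Proof.* A Legendrian arc parallel to a leaf cuts off a half-disc, and pushing $A$ across it destabilizes $A$. If the gap is not special, the half-disc misses $K$, and the segment is long enough for the book to remain Legendrian. This contradicts minimality. ∎

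So the tree dual to such a diagram has $O(n)$ leaves. The diagram therefore has $O(n)$ maximal bands. In any subtree, the numbers of black and white regions differ by $O(n)$.

Let $a_1,\dots,a_6$ be points in cyclic order. Suppose an arc in the page crosses the chords $(a_2a_3),(a_1a_4),(a_5a_6)$ and no others. A *move* is the replacement
$$(a_2a_3),\ (a_1a_4),\ (a_5a_6)\ \longmapsto\ (a_1a_2),\ (a_3a_6),\ (a_4a_5).$$
This is the effect of a bypass attached in the direction of increasing $t$. Indeed, of the two ways to rotate the three chords, it is the one whose result $\Gamma^*$ satisfies $\Gamma\prec\Gamma^*$.

A *run* is a sequence of consecutive moves on the points
$$(a_1-i,\ a_2+i,\ a_3-i,\ a_4-i,\ a_5+i,\ a_6-i),\qquad i=0,1,2,\dots,$$
where $a_4=a_3+1$ and $a_1=a_6+1$. Apart from shifting one middle chord, a run destroys the two bands
$$c^2_i=(a_2+i,\ a_3-i),\qquad c^5_i=(a_5+i,\ a_6-i)$$
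and creates the two bands
$$c^1_i=(a_1-i,\ a_2+i),\qquad c^4_i=(a_4-i,\ a_5+i).$$
It *sweeps* four disjoint intervals of points. One can picture it as a stack of parallel saddles.

**Lemma 4.** The wedges can be decomposed into bypass layers and product layers so that the total number $M$ of moves is at most $nW$. All but $O(n^3)$ of these moves belong to one of $O(n^3)$ runs.

*Proof.* Consider a wedge from $\Gamma$ to $\Gamma'$. Order the chords of $\Gamma'$ by repeatedly deleting a leaf, with each maximal band deleted in consecutive steps. We create the chords in this order, and call those already created *finished*. Deleting a common leaf from two diagrams does not affect $\prec$, so finished chords can be ignored when checking that relation.

Let $(a_1a_2)$ be the next chord. If it is already present, do nothing. Otherwise let $a_6$ be the unfinished point preceding $a_1$. The current diagram does not contain $(a_6a_1)$, since that chord would close up with the leaf $(a_1a_2)$ of $\Gamma'$. So the chords at $a_2,a_1,a_6$ are distinct. Call their other ends $a_3,a_4,a_5$.

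The move on these points creates $(a_1a_2)$. Both before and after the move, the three chords and the leaf of $\Gamma'$ connect $a_2$ to $a_3$ and $a_4$ to $a_5$. So the glued curve remains connected, and the bypass exists by (T3). When all chords are finished, the remaining layer is a product by (T1).

To count runs, split the process at the ends of the maximal bands of $\Gamma'$, and whenever $a_1$ or $a_2$ comes next to a special gap. This gives $O(n)$ stretches.

In the interior of a stretch, the chord after $(a_1a_2)$ is $(a_1-1,a_2+1)$. By Lemma 3, neither $(a_2a_3)$ nor $(a_5a_6)$ is a leaf. Hence every move is followed by another move. The successive chords $(a_2a_3)$ are nested and have not been altered earlier in the stretch. The same is true of the successive chords $(a_5a_6)$.

So, with $O(n)$ exceptions, the regions just behind both chords are strips. In that case the next move is on
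$$(a_1-1,\ a_2+1,\ a_3-1,\ a_3,\ a_5+1,\ a_6-1).$$
Consecutive moves of this form constitute a run. Each wedge therefore contributes $O(n^2)$ runs and $O(n^2)$ other moves. ∎

### 4.2. Counting the moves

**Lemma 5.** $M=W+O(n^4)$.

*Proof.* For a move, let *sector $i$* be the part of the page outside the support of the move that lies between the dividing arcs leading to $a_i$ and $a_{i+1}$. Put $s_i=a_{i+1}-a_i$, so that $\sum s_i=W$. A move is unchanged when all its indices are shifted by $3$. We may therefore assume that the odd sectors are black next to the support.

Mark one point in each region, moving continuously with the page. During a move, put the marked points of the four changing regions in sectors $1,5$ (black) and $2,4$ (white). The black points and the white points trace out two closed braids. We compute their linking number $\lambda$ in two ways.

*First computation.* Forget $K$, so that all pages can be taken to be $t=\text{const}$ for $r\le2$. Let $\eta$ be a nowhere zero 1-form equal to $dt$ outside $\{r<1\}$ and to $f(r)\,dt+g(r)\,d\phi$ inside. Here $g\neq0$ for $r<1$, and $f>0$ for $r>0$. The homotopy class of $\ker\eta$ depends only on the sign of $g$.

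The forms $\alpha$ and $\eta$ are proportional exactly at the singularities of the characteristic foliations outside $\{r<1\}$. Reducing $\alpha$ modulo $\eta$ gives a vector field on each page, truncated at $r=1/2$. Outside $\{r<1\}$ it directs the characteristic foliation. Inside, its radial component is proportional to $g\sin(k\phi+t)$.

For one choice of the sign of $g$, this field points out of every black region and into every white region, along their entire boundaries. So the zeros in each region have total index $1$.

At a bypass, no zeros appear or disappear, by (T3). The zeros of the black region in sector 3, together with the positive saddle involved, pass from one black region to another. They have total index $0$ and stay connected by separatrices, so they can be cancelled against one another. The same holds for the white zeros in sector 6.

It follows that the curves where $\alpha$ is a positive, respectively negative, multiple of $\eta$ have linking number $\pm\lambda$. This is the Hopf invariant that measures the difference between $\xi$ and $\ker\eta$. Since $\xi$ is the standard structure,
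$$\lambda=O(1). \tag{2}$$

*Second computation.* Draw the labelled points evenly spaced on a circle, with straight chords. Measure angles so that a full turn is $W$.

For a black point $u$ and a white point $v$, take the chord bounding the region of $v$ that separates $v$ from $u$. Let $\theta(u,v)$ be the midpoint of the boundary arc on the side of that chord containing $u$. This direction is less than a right angle from the direction of $u-v$.

During each move we may keep the marked points fixed in gaps. So the total winding of $u-v$ is the sum of the jumps of $\theta(u,v)$, each taken with absolute value less than $W/2$.

Only the two white points $v_2,v_4$ of the changing regions produce jumps. The table gives twice the jump, read off from the endpoints of the chords.

| sector of $u$ | $v_2$ | $v_4$ |
|---|---|---|
| 1 | $s_3+s_4+s_5+s_6$ | $-s_5-s_6$ |
| 2 | $0$ | $-s_5-s_6$ |
| 3 | $-s_1-s_6$ | $-s_5-s_6$ |
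| 4 | $-s_1-s_6$ | $0$ |
| 5 | $-s_1-s_6$ | $s_1+s_2+s_3+s_6$ |
| 6 | $\mu(u)$ | $s_2+2s_3+s_4-\mu(u)$ |

Here $\mu(u)$ depends on $u$, but it cancels in the sum. Let $b_i$ be the number of black points in sector $i$. The total jump $J$ of the move satisfies
$$\begin{aligned}2J={}&b_1(s_3+s_4)-b_2(s_5+s_6)-b_3(s_1+s_5+2s_6)\\&-b_4(s_1+s_6)+b_5(s_2+s_3)+b_6(s_2+2s_3+s_4).\end{aligned}$$
This expression vanishes when $b_i=s_i/4$. By Lemma 3, $b_i=s_i/4+O(n)$. Hence $J=O(nW)$ for every move.

In a run, $s_3=s_6=1$ and $b_3=b_6=0$, so
$$2J=b_1(s_4+1)-b_2(s_5+1)-b_4(s_1+1)+b_5(s_2+1).$$
For the next move of the run, sectors $1,2,4,5$ have lengths $s_1+2,\ s_2-2,\ s_4+2,\ s_5-2$. They contain $b_1,\ b_2,\ b_4+1,\ b_5-1$ black points. The colours next to the support are reversed, so we shift the indices by $3$ and obtain
$$2J'=(b_4+1)(s_1+3)-(b_5-1)(s_2-1)-b_1(s_4+3)+b_2(s_5-1).$$
Therefore
$$2(J+J')=2(b_4+b_5-b_1-b_2)+s_1+s_2+2=W/2+O(n).$$
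By Lemma 4, the sum of all the jumps is $M/8+O(n^4)$ full turns.

Finally, the labelled points themselves rotate by $-2/W$ of a turn as $t$ goes once around. There are $W/4+O(n)$ marked points of each colour, so this rotation contributes $-W/8+O(n^2)$. Thus
$$\lambda=(M-W)/8+O(n^4).$$
Comparing with (2) proves the lemma. ∎

### 4.3. Valence

The *stations* are the pages $F_j$, together with the pages just before and after each run or other move. Call a point *exceptional* if it is one of the following:

- an endpoint of a special gap;
- an endpoint of a chord that, in some station, meets $K$ or borders a region that is not a strip;
- one of the six points of a move that is not in the interior of a run;
- a point joined to one of the above by a chord in some station.

There are poly exceptional points. Put $\tau=Cn$, and call a point *generic* if it is more than $\tau$ away from every exceptional point.

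Let $I$ be the interval of radius $\tau$ about a generic point. In every station, $I$ is one end of a band that misses $K$. This band changes only when a run sweeps all of $I$. Its far end is then replaced by a disjoint interval. The *valence* of the point is the number of runs that sweep it.

**Lemma 6.** All but poly points are generic and have valence $4$.

*Proof.* Each move of a run sweeps four points. So the valences sum to at most $4M+\mathrm{poly}$, which is $4W+\mathrm{poly}$ by Lemma 5. It therefore suffices to show that every generic point $j$ has valence at least $4$.

Suppose $j$ is joined to $j'$ in the initial page. After a full turn, $j+2$ is joined to $j'+2$, so $j$ is joined to $j'+4$. This excludes valences $0$ and $1$.

If the valence is $2$, the two far ends $I_\pm$ and the two corresponding families of pages satisfy the hypotheses of an exchange. Here and below we shorten $I$ by $O(1)$ to absorb the drift of the labels.

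If the valence is $3$, name the far ends so that $I,I_+,I_0,I_-$ are in cyclic order. Let $T_+,T_0,T_-$ be the corresponding families of pages. Each arc $K_j$ in $T_0$ lies on one side of the band from $I$ to $I_0$. Those on the side of $I_-$ do not separate $I$ from $I_+$, and those on the other side do not separate $I$ from $I_-$. Arcs on opposite sides commute. So we can move the first kind into $T_+$ and the second kind into $T_-$, and an exchange is again possible.

In either case, take $\beta_\pm$ to be the bands from $I$ to $I_\pm$. Realize the four new arcs near the ends of these bands, as Legendrian arcs disjoint from the dividing set. The new binding omits almost all of $I_+$ and $I_-$, so the weight drops by $4\tau-O(1)$. Restoring the twisting condition on the segments costs $O(n)$. For large $C$ this contradicts minimality. ∎

## 5. The Euclidean part

### 5.1. A complex of cubes

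In a complex of unit cubes, a vertex is *regular* if eight cubes surround it as in $\mathbb R^3$. Otherwise it is *singular*.

**Lemma 7.** There is a finite complex $Y\subset S^3\setminus K$ of unit cubes with these properties.

(i) $Y$ has local Euclidean coordinates, with vertices at integer points, in which
$$\xi=\ker\bigl(\cos\tfrac{\pi z}{2}\,dx+\sin\tfrac{\pi z}{2}\,dy\bigr).$$
Changes of coordinates preserve the vertical ($z$) direction up to sign.

(ii) $A\cap Y$ is the union of the vertical edges, and the vertical faces lie in pages.

(iii) $Y$ has poly singular vertices, and $A\setminus Y$ consists of poly arcs of poly total twisting.

*Proof.* Call the bands $c^2$ and $c^5$, in the page where their run begins, *walls*. By flexibility, we may assume that each wall is ruled by Legendrian arcs parallel to $A$, as in (1). This Legendrian fibration extends to a neighbourhood of the walls and of $A$.

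Four walls meet at a generic point of valence 4. Bend them near $A$, keeping them fibred, until they meet at right angles. Give the local space of fibres a Euclidean metric in which each wall projects to a unit segment.

A contact manifold fibred by Legendrian arcs is locally the space of contact elements of the base. So if $\pi z/2$ denotes the angle of the contact element, we obtain the coordinates of (i) near the walls.

Now take the stack of saddles of a run, together with the product regions that carry its two new bands forward until they become walls. Cut this where it passes a point that is not generic of valence 4, and discard the parts near such points. The pieces are square prisms, each bounded on its sides by four walls. They miss $K$ and have disjoint interiors.

We check that $z$ is single valued around a prism. Suppose two walls meet at a right angle. By (1), the point $j$ of the later wall lies halfway between the points $j-1$ and $j$ of the earlier one.

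Since $a_4=a_3+1$ and $a_1=a_6+1$, each of $c^1_i$ and $c^4_i$ has one end halfway between $c^2_{i-1}$ and $c^2_i$. Its other end is halfway between $c^5_{i-1}$ and $c^5_i$. So we may give $c^2_i,c^5_i$ the height $2i$, and $c^1_i,c^4_i$ the height $2i-1$.

A neighbourhood of the four walls is thus contactomorphic to a neighbourhood of the sides of a prism in the model (i). Near each end, choose a Legendrian curve with $tb=-1$ going once around the sides. Span it by a convex disc in the prism, with the same characteristic foliation as in the model. By (T1), the identification extends over the ball between the two discs.

Let $Y$ be the union of the resulting cubes. By Lemma 6 there are poly prisms, and only poly points have been discarded. This gives (iii). ∎

### 5.2. Short periods

For this subsection, let $Y\subset S^3$ be any finite complex of unit cubes with at most $L$ singular vertices. Call a vertex *bad* if it lies in a cube that has a singular vertex.

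A *frame* is a regular vertex together with an orientation-preserving identification of its eight cubes with those around $0\in\mathbb Z^3$. It continues to a local isometry $f$ from round balls about $0$ into $Y$. The *depth* of the frame, or of its vertex, is the first radius at which a lattice point is sent to a bad vertex.

A *period* is a nonzero vector $v\in\mathbb Z^3$, shorter than the depth, such that $f(p+v)=f(p)$ for all $p$ near $0$. Three facts follow directly from the definitions.

- Depth changes by at most $1$ along an edge.
- A period $v$ persists along any edge path on which the depth exceeds $|v|+1$.
- Only $O(LR^3)$ vertices have depth at most $R$.

**Lemma 8.** There is $R=O(L^2)$ such that every frame of depth at least $R$ has a period of length at most $R/10$.

*Proof.* Let $B=O(L)$, with $B\ge L$, bound the number of frames at bad vertices in any such complex. Put $\rho=CB^2$.

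Suppose a frame has depth $d\ge100\rho$ and no period of length at most $10\rho$. We will construct a complex in $S^3$ with fewer singular vertices, in which this frame has depth at least $d-O(B)$ and still has no such period. Starting from $d\ge200\rho$, this could be repeated more than $L$ times, which is absurd. So $R=200\rho$ will do.

The depth is finite, because $S^3$ is not flat. Change coordinates so that a first bad lattice point is the origin, and the centre $o$ of the ball satisfies $o_3\le-\max(|o_1|,|o_2|)$. The ball then contains the box $[-\rho,\rho]^2\times[-10\rho,-4\rho]$.

*Step 1: planes $x=a$ and $y=b$.* Continue $f$ along each lattice column above this box, up to height $\rho$ or until it reaches a bad vertex. The frames obtained are all distinct. Otherwise, moving two equal frames down by $5\rho$ would give a short period.

So at most $B$ columns are blocked. Call a lattice plane $x=a$ or $y=b$ *good* if it contains no blocked column. The map $f$ is a local isometry near the good planes.

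*Step 2: planes $z=h$.* There are $2B+1$ consecutive good planes $y=b$ with $b\in[-\rho,-\rho/2]$. At each height $h\in[-\rho,\rho]$, start from these rows. Continue $f$ row by row in the $y$ direction, until reaching $y=\rho$ or a row that contains a bad vertex. Any of these rows that lies in a good plane $y=b$ agrees with Step 1, because the two agree where the row crosses a good plane $x=a$.

Suppose the same bad frame stops the process at both $(a,b,h)$ and $(a',b',h')$. For some $j$ with $1\le j\le2B+1$, both $y=b-j$ and $y=b'-j$ are good. Going back $j$ rows gives two equal frames of Step 1, so $h=h'$.

Hence the process stops at no more than $B$ heights. Call the other planes $z=h$ good.

*Step 3: $f$ is injective on the union of the good planes, within distance $O(B)$ of the origin.* Suppose $f(p)=f(p')$. Then $f\circ g=f$ near $p$, for an orientation-preserving symmetry $g$ of the lattice with $g(p)=p'$.

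A good plane through $p$ shares a line with the $g$-preimage of a good plane through $p'$. The identity $f\circ g=f$ continues along this line. From there it continues to the connected union $\Pi$ of the good planes whose $g$-images are also good, within distance $\rho/4$ of the origin.

All but $O(B)$ lattice planes belong to $\Pi$. So there is a lattice point $q$, with $|q|=O(B)$, such that all three coordinate planes through each of $q,gq,\dots,g^{12}q$ belong to $\Pi$. Now $g^{12}$ is a translation, and the frames at $q$ and $g^{12}q$ are equal. By Step 1, $g^{12}=1$.

Thus $g$ is either trivial or a rotation whose axis passes within $O(B)$ of the origin. Such an axis meets $\Pi$, where $f$ is locally injective. So $g=1$.

*Step 4: surgery.* Choose a box of size $O(B)$ with the origin in its interior and with its faces in good planes. By Step 3, its boundary maps to an embedded sphere $\Sigma$.

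By Alexander's theorem, $\Sigma$ bounds a ball in $S^3$ on the side corresponding to the interior of the box. This ball contains a singular vertex. Otherwise it would be flat and would develop isometrically onto the box, and the origin would not be bad. Replace the part of $Y$ in this ball by the solid box. This reduces the number of singular vertices.

Every vertex of $\Sigma$ has depth $O(B)$. So the image of the ball of radius $d-O(B)$ about $o$ misses $\Sigma$. This smaller ball can be reached from the outside of $\Sigma$ by descending a distance $O(B)$ in a good plane. By Step 3, that path does not meet $\Sigma$ again. So the surgery does not affect the smaller ball, as required. ∎

### 5.3. Removing the twisting

Return to the complex $Y$ of Lemma 7.

**Lemma 9.** There are $R_1,R_2=\mathrm{poly}$, with $R_2\ge10R_1$, such that every frame of depth at least $R_2$ has a horizontal period of length at most $R_1$.

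*Proof.* Two independent periods have a horizontal integer combination of at most quadratic length. So it suffices to find, for a sufficiently deep frame, either a horizontal period or two independent periods, of poly length.

Take $R$ from Lemma 8. The vertices of depth at least $R$ span a subcomplex; let $Y_0$ be the component containing our frame. We may assume that all periods of length at most $R/10$ are parallel to one vector $v$, which is not horizontal. Nor is $v$ vertical, since $A$ is not contained in $Y$.

The closed geodesics parallel to $v$ fibre a neighbourhood of $Y_0$. They can be oriented coherently, because $S^3$ contains no Klein bottle. This orients the vertical direction on $Y_0$.

Let $\Phi$ be the sum of the horizontal squares of $Y_0$, cooriented upwards. Its boundary consists of poly horizontal edges, all at depth less than $R+3$.

The vertices of $Y_0$ of depth at least $R+5$ form poly maximal vertical segments. Follow the $x$-axis of our frame. Within poly steps it meets one of these segments twice, with parallel frames. This gives a loop $\ell$ made of $a\le\mathrm{poly}$ horizontal edges and one vertical arc, of signed length $s$. Then
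$$s=\ell\cdot\Phi=\operatorname{lk}(\ell,\partial\Phi).$$

Both $\ell$ and $\partial\Phi$ consist of subarcs of $A$ and poly arcs in pages. Fold the open book onto a half-plane, drawing the arcs in pages as semicircles. Two semicircles cross at most once, so $|s|\le\mathrm{poly}$.

We thus have a period $(a,0,s)$ of poly length, with $a\ne0$. In the same way, the $y$-axis gives a period $(0,a',s')$ with $a'\ne0$. These two periods are independent. ∎

Let $Q\times S^1\subset S^3\setminus K$, and let $g$ be a diffeomorphism of $Q$ that is the identity near $\partial Q$. Write $\tilde g$ for $g\times\mathrm{id}$, extended by the identity to $S^3$.

**Lemma 10.** There is a submanifold $U=Q\times S^1\subset S^3\setminus K$, possibly empty, with the following property. The mapping class group of $Q$ rel boundary has an element $h$ and a generating set $\{g_i\}$ such that $\tilde h(\mathcal B)$ and all the books $\tilde g_i\tilde h(\mathcal B)$ are poly-short for $\xi$.

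*Proof.* *The circle bundle.* At depth at least $R_2$, the horizontal periods of length at most $R_1$ are all parallel. Otherwise the nearby horizontal surfaces would be tori, and Lemma 7(i) would contradict (T5).

So the deep part of $Y$ is Seifert fibred by closed horizontal geodesics. There is no Klein bottle in $S^3$, so the fibres can be oriented coherently. The only possible nontrivial linear holonomy is then the half turn about the fibre direction. Exceptional fibres therefore have multiplicity $2$. Each component has at most one, since two would give a Klein bottle.

Let $(v_1,v_2,0)$ be the primitive lattice vector along the fibres. The functions $u=v_1y-v_2x$ and $z$ are local coordinates on the base. They are unique up to integer translations and a simultaneous change of sign, so they tile the base by unit squares.

Let $Q$ be a small regular neighbourhood of the squares over which all vertices of the cubes met have depth at least $2R_2$, with small discs around the cone points removed. Let $U$ be its preimage. Then $U=Q\times S^1$. The surface $Q$ is planar, because every torus in $S^3$ separates.

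Only poly vertices have depth at most $3R_2$. It follows that:

- $\partial Q$ has poly components and meets poly squares;
- $A\setminus U$ has poly total twisting;
- $A\cap U$ consists of poly vertical arcs.

These vertical arcs project to a system $a$ of disjoint proper arcs in $Q$. Arcs with the same projection differ by a rotation of the fibres, and such rotations preserve $\xi$.

*The dividing set.* In local orthonormal coordinates, with $\varphi$ along the fibres and $y'$ horizontal across them,
$$\xi=\ker(\cos\theta\,d\varphi+\sin\theta\,dy'),\qquad \theta=\pi z/2+\text{const}.$$
Let $c\subset Q$ be the set where $\cos\theta=0$. It has poly endpoints. Its closed components are geodesics, so none bounds a disc. No three of them are parallel, by (T5). Hence $c$ has poly components.

Discard any component of $Q$ that misses $c$. Each arc of $A$ over such a component has twisting $O(1)$.

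*Legendrian lifts.* We claim that $\tilde g(\mathcal B)$ is poly-short whenever $|g(a)\cap c|\le\mathrm{poly}$.

Isotope each arc of $g(a)$ so that it meets $c$, and so that $y'$ is constant near every crossing. This adds poly crossings. The arc then has Legendrian lifts, given by
$$d\varphi=-\tan\theta\,dy'.$$
Since $\tan\theta$ is unbounded near $c$, a small sideways detour next to a crossing changes the total displacement in $\varphi$ by any prescribed real amount. So $\tilde g(A\cap U)$ is isotopic rel ends to a union of Legendrian lifts. For arcs with the same projection, use rotated copies of one lift.

By Lemma 7(ii), the page framing along each arc agrees with the fibre framing to within $O(1)$, and $\tilde g$ preserves the fibres. Along a lift, $\xi$ contains the fibre direction only over $c$. So the twisting of each lift is $O(|g(a)\cap c|+1)$ in absolute value. Stabilizing the segments as necessary proves the claim.

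*Choice of $h$ and $g_i$.* By (T6), choose $h$ with $|h(a)\cap c|\le\mathrm{poly}$. Extend $h(a)\cup c$ to a cell decomposition of $Q$ of poly size.

In each component, join one boundary circle to all the others by disjoint arcs that follow a spanning tree. These arcs determine the standard generators $g_i$, which are Dehn twists about curves enclosing one or two boundary circles. Each such curve meets $h(a)\cup c$ poly times. So $|g_ih(a)\cap c|\le\mathrm{poly}$, and the claim applies to $h$ and to every $g_ih$. ∎

## 6. Proofs of the main results

**Proof of Theorem B.** Choose $P=\mathrm{poly}$ large enough for Lemmas 2 and 10. Then take $D$ large enough for Lemma 2(b).

For a book $\mathcal B$, define $S(\mathcal B)=S(\xi)$, where $\xi$ is any realization for which $\mathcal B$ is $P$-short. By Lemma 2, this is well defined and is unchanged by isotopies, commutations and exchanges. If a diffeomorphism $f$ is the identity near $K$, then $S(f\mathcal B)=f_*S(\mathcal B)$.

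Let $\xi$ be any realization with $tb\ge-N$. Prepare it, which does not change $S(\xi)$. Let $\mathcal B$ be the book of least weight from Section 4. By Lemma 10,
$$S(\xi)=\tilde h_*S(\mathcal B)=(\tilde g_i)_*\tilde h_*S(\mathcal B)\qquad\text{for all }i.$$
So every $\tilde g_i$ fixes $S(\xi)$. The $g_i$ generate the mapping class group, so $\tilde h$ fixes it too. Therefore
$$S(\xi)=S(\mathcal B)=S(\mathcal B_0),$$
which does not depend on $\xi$. ∎

**Proof of Theorem A.** A grid diagram $G$ determines Legendrian types $\mathscr L_+(G)$ and $\mathscr L_-(G)$, for the standard contact structure and its mirror image. Size-preserving moves keep both types. Stabilizations of type I keep $\mathscr L_+$ and stabilize $\mathscr L_-$, with either sign available. Stabilizations of type II do the reverse [OST, DP].

Let $\mathrm{Sym}(G)$ be the mapping class group of the pair consisting of $S^3$ and the link. Let $\mathrm{Sym}_+(G)$ be the subgroup induced by sequences of size-preserving moves and type I stabilizations and destabilizations. Define $\mathrm{Sym}_-(G)$ in the same way using type II. We use two facts.

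1. The diagrams $G'$ with $\mathscr L_\pm(G')=\mathscr L_\pm(G)$ form exactly $|\mathrm{Sym}_-(G)\backslash\mathrm{Sym}(G)/\mathrm{Sym}_+(G)|$ classes under size-preserving moves. This is [DP, Corollary 4.9], restated as [PS, Theorem 1].

2. A symmetry induced by a Legendrian isotopy for the mirror structure lies in $\mathrm{Sym}_-(G)$. This comes from the usual translation of Legendrian isotopies into grid moves [OST, §4]. Fronts are approximated by staircases, and each Legendrian Reidemeister move is replaced by local grid moves. The resulting sequence follows the given isotopy, so it induces the same symmetry.

Every component of a diagram of size at most $n$ has $tb\ge-O(n^2)$ for both structures. Take $D$ from Theorem B. Stabilize the two given diagrams until every component has $(tb,rot)=(-D,0)$ for both structures. This takes polynomially many stabilizations.

By Theorem B and its mirror image, the resulting diagrams have the same $\mathscr L_+$ and the same $\mathscr L_-$. By the last assertion of Theorem B and fact 2, $\mathrm{Sym}_-=\mathrm{Sym}$. Fact 1 completes the proof. ∎

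**Proof of the Corollary.** (1) Each diagram is planar isotopic to a grid diagram of polynomial size, and each grid move is a composition of polynomially many Reidemeister moves [D, L1]. Theorem A joins the two grid diagrams through diagrams of size at most $m$, where $m$ is polynomial in $c$. There are $2^{O(m\log m)}$ such diagrams, and a shortest path visits each at most once.

(2) Each closed braid is represented by a grid diagram of polynomial size. A grid diagram of size $m$ gives a closed braid with at most $m$ strands. Grid moves change this braid by conjugations, stabilizations, destabilizations and Birman–Menasco exchange moves [Cr, NT]. Each such exchange move is realized by Markov moves using one extra strand. Now apply Theorem A.

(3) For smooth links, stabilize as in Theorem A and test whether the results are related by size-preserving moves. This is a reachability problem whose states have polynomial size, so it lies in PSPACE by Savitch's theorem. If orientations or numberings are not prescribed, try all of them.

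For Legendrian links, use only type I stabilizations, until $\mathscr L_-$ has $(tb,rot)=(-D,0)$ on every component. By the proof of Theorem A, the two types $\mathscr L_+$ agree exactly when the resulting diagrams are related by size-preserving moves. ∎
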